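# Approximation Schemes for Multi-Sourcing Inventory Systems with Arbitrary Lead Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a periodic-review inventory system in which one product can be bought from several suppliers, the faster ones charging more. Demand is i.i.d., shortages are backlogged, and the goal is to minimize the long-run average cost. The exact dynamic program is exponential in the lead times, even with two suppliers. Existing guarantees concern asymptotic regimes or special demand distributions.

We give a polynomial-time approximation scheme for dual sourcing with arbitrary lead times, arbitrary costs, and any tabulated demand distribution. The scheme extends to any constant number of suppliers, provided that demand is not extremely close to deterministic. Under the same proviso, it runs in quasi-polynomial time for any number of suppliers.

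The algorithm solves a hybrid linear program in which slow suppliers receive standing orders and fast suppliers receive state-dependent batches. Each supplier's schedule is revised only a constant number of times per lead time. To prove that this suffices, we run a near-optimal policy on a randomly slowed clock and average over the clock.

## 1. Introduction

Firms often buy one product through several channels that trade price against speed, such as ocean, rail and air freight. With two suppliers whose lead times differ by one period, order-up-to rules are optimal (Fukuda 1964). This structure is lost when the gap is larger (Whittemore and Saunders 1977) or when a third supplier is added (Feng et al. 2006). Optimal orders can then depend on the whole pipeline of outstanding orders, and the number of possible pipelines is exponential in the lead times.

Research has therefore concentrated on heuristics. Examples are dual-index policies (Veeraraghavan and Scheller-Wolf 2008), tailored base-surge policies (Allon and Van Mieghem 2010), capped dual-index policies (Sun and Van Mieghem 2019), and machine-designed policies (Gijsbrechts et al. 2022, Baek 2026). They perform well in experiments, and some are optimal in a limit. This work leaves open whether a policy within a factor $1+\varepsilon$ of the optimum can be computed in polynomial time on every instance.

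We answer this question positively for two suppliers, and extend the answer to more. Our scheme resembles a design that AmaniHamedani, Aouad and Saberi (2025) developed for matching queues. They split a network into "long" and "short" components, control the former by static rates and the latter by a state-dependent LP, and settle postponed matches through a buffer. Our scheme has a similar split of suppliers. The main obstacle is that no supplier can be made entirely static, however long its lead time. We show that it can be made static over a constant fraction of its own lead time.

**Problem formulation.** Demands $D_1,D_2,\dots$ are i.i.d. on $\{0,\dots,M\}$, with mean $\mu$. We write
$$\sigma=1-\max_d\Pr[D_1=d]$$
and assume $\sigma>0$. There are $J$ suppliers, with integer lead times $L=L_1>\dots>L_J\ge1$ and unit costs $0=c_1<\dots<c_J$. This ordering is without loss, since a supplier that is neither faster nor cheaper than another can be removed. The normalization $c_1=0$ is standard (Sheopuri et al. 2010). It removes an unavoidable cost, and so makes relative approximation harder.

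At time $t\ge0$, after seeing $D_t$, a policy places nonnegative real orders. An order from supplier $j$ arrives in period $t+L_j$. If $x^j_t$ is the quantity received from $j$ in period $t$, the net inventory satisfies
$$Y_t=Y_{t-1}+\sum_{j}x^j_t-D_t. \tag{1}$$
The system starts with $Y_0=0$ and no outstanding orders. Policies may be randomized and history dependent. With holding cost $h>0$, backlog cost $b>0$, and $g(y)=hy^++by^-$, the cost of a policy is
$$C(\pi)=\limsup_{T\to\infty}\frac1T\sum_{t=1}^T\mathbb E\Big[\sum_jc_jx^j_t+g(Y_t)\Big].$$
Let $\mathrm{OPT}=\inf_\pi C(\pi)$. The input $\mathcal I$ lists the $M+1$ demand probabilities and the costs in binary. Lead times are counted in unary, since a single pipeline already has length $L$.

### 1.1 Standing Orders versus Adaptive Policies

A tailored base-surge policy orders a constant amount from the slow supplier. Xin and Goldberg (2018) prove that the best such policy is asymptotically optimal as $L\to\infty$ with all other data fixed. This suggests using a constant order when $L$ is large and dynamic programming otherwise. The following example shows that no cutoff depending only on $\varepsilon$ works.

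Take $J=2$, $L_2=1$ and $h=b=c_2=1$. Demand is $0$ with probability $\sigma=L^{-4}$ and $1$ otherwise. Ordering up to $L$ from supplier 1 costs $L\sigma$, so $\mathrm{OPT}\le L^{-3}$.

Now fix a constant order $1-\delta$ from supplier 1, and use supplier 2 in any way. Finite cost requires $\delta\ge\sigma$ and an average fast order of at least $\delta-\sigma$. Suppose $\delta\le1/2$, and let $n=\lfloor1/(2\delta)\rfloor$. With probability at least $n\sigma/2$, some demand in $(t,t+n]$ is zero, and then $Y_{t+n}-Y_t\ge1/2$. The average of $\mathbb E|Y_t|$ is thus at least $n\sigma/8\ge\sigma/(32\delta)$. The total cost is at least
$$\delta-\sigma+\frac{\sigma}{32\delta}\ \ge\ \sqrt{\sigma/8}-\sigma .$$
The last bound also holds for $\delta>1/2$. Every policy with a constant slow order therefore costs $\Omega(L)\cdot\mathrm{OPT}$.

### 1.2 Overview of Results and Techniques

Our main result concerns a constant number of suppliers.

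> **Theorem 1.** For every $\varepsilon\in(0,1)$, a policy of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in time
> $$\mathrm{poly}(|\mathcal I|)\cdot\Big(\frac{LM}{\varepsilon\sigma}\Big)^{O(J^2/\varepsilon^2)}.$$
> For $J=2$, the time is $\mathrm{poly}(|\mathcal I|)\cdot(LM/\varepsilon)^{O(1/\varepsilon^2)}$ and all orders are integers. In particular, dual sourcing admits a polynomial-time approximation scheme (PTAS).

The costs affect the running time only through their bit length. For fixed $J\ge3$, the scheme is polynomial whenever $1/\sigma$ is polynomially bounded. For example, $1/\sigma\le N$ for any nondegenerate empirical distribution of $N$ observations.

A reduction to few suppliers gives our second result.

> **Corollary 1.** For any number of suppliers and every $\varepsilon\in(0,1)$, a policy of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in time
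> $$\mathrm{poly}(|\mathcal I|)\cdot\Big(\frac{LM}{\varepsilon\sigma}\Big)^{O(\varepsilon^{-4}\log^2(2L_1/L_J))}.$$

**The Window LP.** We divide the calendar of supplier $j$ into windows of length about $\varepsilon^2L_j/J$. Within a window, the supplier delivers at a constant rate, plus one batch. A pipeline is then described by $O(J^2/\varepsilon^2)$ numbers. After discretization, the best such policy solves an LP over state-action frequencies (Section 2).

**Random clocks.** To compare this LP with the optimum, we let a near-optimal policy ignore a small random set of periods, and we average its orders over that set. After rescaling, the result is feasible for the true demands and costs only slightly more. Its deliveries vary slowly, and they are known a full window earlier than required (Section 3.2).

**Long and short suppliers.** A unit that does not fit the window format can be bought from a faster supplier, or it can be moved in time. We classify suppliers by comparing the prices of these two repairs. Long suppliers receive standing orders and pass the remainder on. Short suppliers deliver in batches. One pivot supplier does both, using its batch to empty a buffer of remainders (Section 3.3). This classification keeps cost ratios out of the guarantee.

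**Related literature.** The closest result is the asymptotic optimality theorem of Xin and Goldberg (2018). Its lead-time threshold depends on the costs, the demand distribution and the fast lead time. Janakiraman et al. (2015) bound the gap of the same policy for a special class of demands. In continuous review with Poisson demand, Xin (2022) obtains a factor 1.79 for capped dual-index policies by an asymptotic analysis, and Tong and Xu (2026) improve these asymptotic guarantees. Levi et al. (2008) give a 2-approximation for the related lost-sales model. The schemes of Halman et al. (2009) and Chen et al. (2014) apply to dynamic programs of fixed dimension. We know of no earlier polynomial-time algorithm for periodic-review dual sourcing with even a constant ratio on all instances.

The LP over state-action frequencies, the long/short split and the buffer resemble the design of AmaniHamedani et al. (2025), although their LP is a relaxation and ours is a restriction. Passing to a stationary process and applying Jensen's inequality follows Xin and Goldberg (2016, 2018). Our integer rounding for two suppliers is the common-threshold rounding of discrete convex analysis (Murota 2003); see Hua et al. (2015) for discrete convexity in dual sourcing. Rounded constant rates are the regular sequences of Hajek (1985). To our knowledge, the random-clock argument is new.

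### 1.3 Multi-Sourcing Applications

Allon and Van Mieghem (2010) describe a manufacturer supplied from China and Mexico, where the cheaper source is five to ten times slower. Their policy assigns a base flow to the distant plant and demand surges to the nearby one. Our analysis gives a version of this advice that holds for all parameters. The base flow should be revised a bounded number of times per lead time, and it may need an occasional batch. Section 4 also bears on the choice of a supplier base: a firm loses little by keeping only the cheapest supplier in each narrow band of lead times.

### 1.4 Further Notation and Terminology

Throughout, $m=\min\{h,b\}$, $q=\lceil14/\varepsilon\rceil$, and $S_t=D_1+\dots+D_t$. The *position* is the net inventory plus all outstanding orders. Since $Y_t+D_t$ is independent of $D_t$, and $\mathbb E|y-D_t|$ is minimized at an integer $y$, we have
$$\mathrm{OPT}\ge m\sigma. \tag{2}$$

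A *warm-start policy* may begin with a random net inventory and random outstanding orders, independent of $D_1,D_2,\dots$. A policy is *$K$-bounded* if $|Y_t|\le K$ and $x^j_t\le K$ almost surely, for all $t$ and $j$.

## 2. A Hybrid Linear Program

Set
$$B_0=35qJL^2M,\qquad B=4JLB_0,\qquad G=\begin{cases}1&\text{if }J=2,\\ \lceil qJ/\sigma\rceil&\text{otherwise.}\end{cases}$$

**Windows.** Let $k_j$ be the largest power of two not exceeding $\max\{1,L_j/(2Jq^2)\}$. Then
$$L_j<4Jq^2k_j,\qquad\text{and}\qquad L_j\ge2Jq^2k_j\ \text{ whenever }k_j\ge2. \tag{3}$$
The *$j$-windows* are the intervals $(ik_j,(i+1)k_j]$, for $i\in\mathbb Z$. Each $j$-window lies inside one $(j-1)$-window. The *decision time* of a $j$-window is its first period minus $L_j$.

A *window policy* is a warm-start policy that fixes all receipts from supplier $j$ in each $j$-window at that window's decision time. Windows with negative decision times are fixed as part of the initial condition.

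**Profiles.** Let $\mathcal P_j$ be the set of vectors $v\in(G^{-1}\mathbb Z\cap[0,B])^{k_j}$ such that, for some $\alpha\in[0,1]$ and $\rho\in[0,GB]$,
$$Gv_s=\lfloor\alpha+\rho s\rfloor-\lfloor\alpha+\rho(s-1)\rfloor\qquad\text{for }1<s<k_j. \tag{4}$$
The interior entries form a rounded standing order. The first and last entries are free, so they can carry a batch.

The floors in (4) are constant on each face of the arrangement of lines $\alpha+\rho s=n$, where $1\le s\le k_j$ and $n\in\mathbb Z$. Only $O(k_j^2GB)$ of these lines meet the parameter rectangle. Hence $\mathcal P_j$ has size $\mathrm{poly}(LGB)$ and can be listed in that time.

A *lattice policy* is a window policy whose receipts from $j$ in each $j$-window form a vector in $\mathcal P_j$, and whose net inventory stays in $G^{-1}\mathbb Z\cap[-B,B]$.

**The LP.** The state $\omega$ at time $t$, before ordering, consists of:

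- the residue $t\bmod k_1$;
- the net inventory $Y_t$;
- the profiles of all windows that have decision time before $t$ and end after $t$.

An action $a$ selects a profile for each window with decision time $t$. The pair $(\omega,a)$ determines the receipts in period $t+1$. It therefore determines the expected cost $\gamma(\omega,a)$ of that period and the law $Q(\cdot\mid\omega,a)$ of the next state. We keep only the pairs for which $|Y_{t+1}|\le B$ with probability one. The *Window LP* is
$$
\begin{aligned}
(WLP)\qquad\min_{\xi\ge0}\quad&\sum_{\omega,a}\gamma(\omega,a)\,\xi(\omega,a)\\
\text{s.t.}\quad&\sum_a\xi(\omega',a)=\sum_{\omega,a}Q(\omega'\mid\omega,a)\,\xi(\omega,a)\quad\text{for all }\omega',\\
&\sum_{\omega,a}\xi(\omega,a)=1 .
\end{aligned}
$$
A state holds at most $L_j/k_j+2$ profiles of supplier $j$. By (3), the LP has $(LGB)^{O(J^2q^2)}$ variables and constraints.

Warm starts give no advantage, as the next lemma shows. Its proof is in Appendix A.

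**Lemma 1.** *Every bounded warm-start policy can be converted into a policy that starts empty and has the same cost. The conversion preserves integrality.*

**Lemma 2.** *If a lattice policy has cost $C$, then $(WLP)$ is feasible and $WLP^*\le C$. Conversely, an optimal solution of $(WLP)$ yields a policy of cost $WLP^*$, with integer orders if $G=1$.*

*Proof.* Take a limit point of the expected state-action frequencies of the lattice policy over times $0,\dots,T-1$. Since $D_{t+1}$ is independent of the state and action at time $t$, this point is feasible. Its value is at most $C$.

Conversely, draw the initial pair from an optimal $\xi$. Afterwards, in state $\omega$, choose $a$ with probability proportional to $\xi(\omega,a)$. The balance constraints imply that the pair has law $\xi$ at all times. This is a bounded warm-start policy of cost $WLP^*$, so Lemma 1 applies. ∎

It remains to show that little is lost by restricting attention to lattice policies.

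**Proposition 1.** *$(WLP)$ is feasible and $WLP^*\le(1+\varepsilon)\mathrm{OPT}$.*

## 3. Approximation Scheme for a Constant Number of Suppliers

We prove Proposition 1 by transforming an arbitrary policy into a lattice policy. These transformations are used only in the analysis. The algorithm just solves $(WLP)$.

### 3.1 Bounded Stationary Plans

Extend the demands to an i.i.d. sequence $D=(D_t)_{t\in\mathbb Z}$. A *signal* is a process $z_t=\varphi(D_t,D_{t-1},\dots)$, where $\varphi$ is bounded and measurable. It has *delay $d$* if $\varphi$ ignores its first $d$ arguments.

A *stationary plan* consists of signals $x^1,\dots,x^J\ge0$ and $Y$ that satisfy (1) almost surely, with $x^j$ of delay $L_j$. Its cost is the sum of its *purchase cost* $\sum_jc_j\mathbb Ex^j_0$ and its *inventory cost* $\mathbb Eg(Y_0)$. Sampling $(D_t)_{t\le0}$ artificially turns a plan into a warm-start policy of the same cost.

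**Lemma 3.** *For every policy $\pi$, there is a $B_0$-bounded stationary plan of cost at most $(1+1/q)\,C(\pi)$.*

The proof is in Appendix B.

### 3.2 Random Clocks

A *clock* is a stationary $\{0,1\}$-valued sequence $(\theta_t)_{t\in\mathbb Z}$, independent of $D$, with infinitely many ones in both directions. Period $t$ is a *tick* if $\theta_t=1$ and is *skipped* otherwise. Let $\beta=\mathbb E\theta_0$. Define the tick count by $N_0=0$ and $N_t-N_{t-1}=\theta_t$.

Let $\tilde D_n$ be the demand at tick number $n$. Given the clock, $\tilde D$ has the same law as $D$. For a signal $z$, let $\tilde z_n=\varphi(\tilde D_n,\tilde D_{n-1},\dots)$, and define
$$(\mathcal Tz)_t=\beta^{-1}\,\mathbb E\big[\theta_t\tilde z_{N_t}\mid D\big].$$
Since the clock is stationary, $\mathcal Tz$ is a signal. The operator $\mathcal T$ is linear, and it preserves means and constant upper and lower bounds.

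**Lemma 4.** *Fix a clock.*

1. *If $z$ has delay $d$, and every $d'$ consecutive periods contain at most $d$ ticks, then $\mathcal Tz$ has delay $d'$. In particular, $\mathcal T$ preserves delays.*
2. *If $(x^1,\dots,x^J,Y)$ is a stationary plan, then so is $(\mathcal Tx^1,\dots,\mathcal Tx^J,Y')$, where $Y'_t=\beta^{-1}\mathbb E[\tilde Y_{N_t}\mid D]$. The purchase cost is unchanged. The inventory cost and the bound on $|Y|$ grow by a factor of at most $1/\beta$.*

*Proof.* The variable $\tilde z_{N_t}$ uses only the demands at ticks numbered at most $N_t-d$. As $N_t-d\le N_{t-d'}$, these ticks occur by time $t-d'$. This proves part 1.

For part 2, apply (1) to $\tilde D$:
$$\tilde Y_{N_t}-\tilde Y_{N_{t-1}}=\theta_t\Big(\sum_j\tilde x^j_{N_t}-D_t\Big).$$
Condition on $D$ and divide by $\beta$. Since $\mathbb E[\theta_tD_t\mid D]=\beta D_t$, the new processes satisfy (1). Finally, $g$ is convex and positively homogeneous, so $\mathbb Eg(Y'_0)\le\beta^{-1}\mathbb Eg(Y_0)$. ∎

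We next design a clock that smooths signals. Define
$$\lambda(z)=\mathbb E|z_1-z_0|,\qquad\Delta_w(z)=\mathbb E\Big|\sum_{t=1}^w(z_t-\mu)\Big|.$$

**The $k$-clock.** Given $k\ge1$, let $w=qk$ and $H=Jqw$. Cut time into *epochs* of length $H$, with a uniformly random phase. Independently in each epoch, draw $U$ and $U'$ independently and uniformly from $\{0,\dots,w-1\}$. Then skip a uniformly random set of $k+U+U'$ periods of that epoch. For this clock,
$$\beta=1-\frac{k+w-1}{H}\ge1-\frac2{Jq}. \tag{5}$$

**Lemma 5.** *Suppose that $z$ has delay $d\ge2H$. Under the $k$-clock, $\mathcal Tz$ has delay $d+k$, and*
$$\lambda(\mathcal Tz)\le\Big(1+\frac2{Jq}\Big)\min\Big\{\lambda(z),\ \frac{2\Delta_w(z)}{w^2}\Big\}.$$

*Proof.* Any $d+k$ consecutive periods contain a whole epoch, and hence at least $k$ skipped periods. The claim on the delay follows from Lemma 4.

Fix $t$ and condition on the phase. Note that $\Pr[\theta_t=1]=\beta$ for every phase. Let $(t_0+H,t_0+2H]$ be the epoch containing $t$. Let $\mathcal H$ be generated by $D$, the phase, and the clock up to time $t_0$. Because $z$ has delay $d$, the variables
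$$y_n=\tilde z_{N_{t_0}+n},\qquad n\le d,$$
are $\mathcal H$-measurable. They have the joint law of $(z_n)_{n\le d}$.

The preceding epoch $(t_0,t_0+H]$ contains $H-k-U-U'$ ticks. To average over this number, define
$$f(r)=\frac1{w^2}\sum_{u,u'=0}^{w-1}y_{H-k-u-u'+r},\qquad1\le r\le H+1.$$
All indices here are at most $2H\le d$. Let $R$ have the law of the number of ticks in $(t_0+H,t]$, given $\theta_t=1$. Let $R'$ have the law of the number of ticks in $(t_0+H,t+1]$, given $\theta_{t+1}=1$. Couple $R$ and $R'$ in any way, independently of $\mathcal H$ given the phase. Independence of the epochs gives
$$\beta^{-1}\mathbb E[\theta_t\tilde z_{N_t}\mid\mathcal H]=\mathbb E[f(R)\mid\mathcal H],\qquad
\beta^{-1}\mathbb E[\theta_{t+1}\tilde z_{N_{t+1}}\mid\mathcal H]=\mathbb E[f(R')\mid\mathcal H].$$
The quantity $\lambda_f=\mathbb E|f(r+1)-f(r)|$ depends on neither $r$ nor the phase. Averaging over the phase, Jensen's inequality and the triangle inequality yield
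$$\lambda(\mathcal Tz)\le\mathbb E|f(R')-f(R)|\le\lambda_f\cdot\mathbb E|R'-R|. \tag{6}$$

We bound the two factors in turn. Clearly $\lambda_f\le\lambda(z)$. Moreover, with $n=H-k+r+1$, the sum over $u$ telescopes:
$$f(r+1)-f(r)=\frac1{w^2}\sum_{u'=0}^{w-1}\big(y_{n-u'}-y_{n-w-u'}\big).$$
The last sum is the difference of two sums of $w$ consecutive terms. Hence $\lambda_f\le2\Delta_w(z)/w^2$.

Suppose that $t$ and $t+1$ lie in the same epoch. Swapping $\theta_t$ and $\theta_{t+1}$ maps the law given $\theta_t=1$ to the law given $\theta_{t+1}=1$. This is a coupling with $R'-R\in\{0,1\}$. Otherwise $t$ ends its epoch, which happens with probability $1/H$. In that case $R$ and $R'-1$ both lie in $[H-k-2w+2,\,H-k]$, so $|R'-R|\le2w$. Altogether, $\mathbb E|R'-R|\le1+2w/H=1+2/(Jq)$. Substituting into (6) completes the proof. ∎

### 3.3 Long and Short Suppliers

The following structural result is the core of the analysis.

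**Proposition 2.** *For every $B_0$-bounded stationary plan of cost $C$, there is a $3JLB_0$-bounded window policy of cost at most $\frac{q+7}{q-2}\,C$ with the following form. In each $j$-window, supplier $j$ delivers at a constant rate, plus one batch in the first or last period.*

*Proof.* For a stationary plan, define
$$z^j=\sum_{i\le j}x^i,\qquad u_j=\sum_{i>j}\mathbb Ex^i_0,\qquad w_j=qk_j.$$
Thus $z^j$ is the flow from the $j$ slowest suppliers. Summation by parts writes the purchase cost as
$$\Pi=\sum_{j<J}(c_{j+1}-c_j)\,u_j. \tag{7}$$

**Step 1: Smoothing.** For $j=1,\dots,J$ in this order, apply Lemma 4 with the $k_j$-clock, omitting the indices with $k_j=1$. The numbers $u_j$ and $\Pi$ do not change. Let $\Gamma$ be the initial inventory cost divided by $1-2/q$. By (5), every intermediate plan has inventory cost at most $\Gamma$, receipts at most $B_0$, and $|Y|\le2B_0$. Also,
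$$\Gamma+\Pi\le\frac{q}{q-2}\,C. \tag{8}$$

Fix $j$ with $k_j\ge2$, and consider the plan just before the $k_j$-clock is applied. Summing (1) gives
$$\sum_{t=1}^{w_j}(z^j_t-\mu)=Y_{w_j}-Y_0+\sum_{t=1}^{w_j}(D_t-\mu)-\sum_{t=1}^{w_j}\sum_{i>j}x^i_t.$$
The left side is determined by $(D_t)_{t\le0}$, because $w_j\le L_j$. Conditioning on these demands removes the demand term on the right. Since $m\,\mathbb E|Y_0|\le\Gamma$, we obtain
$$\Delta_{w_j}(z^j)\le2\Gamma/m+w_ju_j.$$
By (3), Lemma 5 applies to $z^j$ at this stage and at every later stage. We use the second term of its minimum at this stage and the first term afterwards. As $(1+2/(Jq))^J\le3/2$, the final plan satisfies
$$\lambda(z^j)\le\frac{6\Gamma/m+3w_ju_j}{w_j^2}. \tag{9}$$

From now on, $x^j$, $z^j$ and $Y$ refer to the final plan. By Lemma 5, $x^j$ has delay $L_j+k_j-1$; this is trivial when $k_j=1$. The same then holds for $z^j$. So the values of $x^j$ and $z^j$ throughout a $j$-window are known at its decision time.

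**Step 2: Standing orders.** Let $r^j_t$ be the minimum of $z^j$ over the $j$-window containing $t$, and let $r^0=0$. The windows are nested and $z^{j-1}\le z^j$, so $r^{j-1}\le r^j$. The remainder $z^j_t-r^j_t$ is at most the total variation of $z^j$ within the window. By (9),
$$\mathbb E\big[z^j_t-r^j_t\big]\le e_j:=\frac{6\Gamma}{qmw_j}+\frac{3u_j}q. \tag{10}$$
This also holds when $k_j=1$, since the remainder is then zero.

**Step 3: Classification.** Set $c_{J+1}=\infty$. The *pivot* $p$ is the smallest index with $c_{p+1}>mw_p$. Suppliers $j<p$ are *long*, and suppliers $j>p$ are *short*.

To *batch* a flow over a window means to deliver its total in a single period. We use the first period if $h\le b$, and the last period otherwise. The new receipts are as follows.

- A long supplier $j$ delivers $r^j-r^{j-1}$.
- The pivot delivers $r^p-r^{p-1}$. It also delivers the remainder $z^p-r^p$, batched over $p$-windows.
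- A short supplier $j$ delivers $x^j$, batched over $j$-windows.

These quantities are nonnegative and known at the relevant decision times, and $r^j-r^{j-1}$ is constant on $j$-windows. Before batching, they sum to $z^J$. Starting from $Y_0$, we therefore obtain a window policy of the required form whose inventory differs from $Y$ only through batching. This difference is at most $JLB_0$, and each receipt is at most $2JLB_0$. The policy is thus $3JLB_0$-bounded.

**Step 4: Cost.** The average flow from suppliers $i>j$ rises by at most $e_j$ if $j<p$, and is unchanged if $j\ge p$. If $p>1$, minimality of $p$ gives $c_p\le mw_{p-1}\le mw_j$ for all $j<p$. By (7) and (10), the purchase cost rises by at most
$$\sum_{j<p}(c_{j+1}-c_j)\,e_j\le\frac{6\Gamma}q+\frac{3\Pi}q.$$

Batching moves each affected unit by fewer than $k_p$ periods. If $h\le b$, it only raises the inventory, which costs at most $h$ per unit and period. If $b<h$, it only lowers the inventory, which costs at most $b$. The inventory cost therefore rises by at most $mk_p(e_p+u_p)$.

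We have $mw_pu_p\le\Pi$, because $c_i>mw_p$ for every $i>p$. Hence
$$mk_p(e_p+u_p)\le\frac{6\Gamma}{q^2}+\frac{3\Pi}{q^2}+\frac\Pi q.$$
Since $q\ge14$, the two increases total at most $7(\Gamma+\Pi)/q$. The claim follows from (8). ∎

### 3.4 Proof of Theorem 1

We first prove Proposition 1. Take a policy $\pi$, and apply Lemma 3 and Proposition 2. For the resulting window policy, define the cumulative receipts
$$X^1_t=Y_0+\sum_{s=1}^tx^1_s,\qquad X^j_t=\sum_{s=1}^tx^j_s\quad(j\ge2).$$
Then $Y_t=\sum_jX^j_t-S_t$. We replace each $X^j$ by a rounded process $\bar X^j$, take its increments as receipts, and set $\bar Y_t=\sum_j\bar X^j_t-S_t$.

**The case $J\ne2$.** Round each $X^j_t$ to $G^{-1}\mathbb Z$, upward if $h\le b$ and downward otherwise. The inventory moves by at most $J/G$, in the cheaper direction. By (2), the added cost is at most $mJ/G\le\mathrm{OPT}/q$.

**The case $J=2$.** Draw a single uniform $V\in[0,1)$ at time $0$, and set
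$$\bar X^1_t=\lfloor V+X^1_t\rfloor,\qquad\bar X^2_t=-\lfloor V-X^2_t\rfloor=\lceil X^2_t-V\rceil.$$
Averaging over $V$ recovers $X^1_t$ and $X^2_t$. The sum $\bar X^1_t+\bar X^2_t$ is a difference of floors whose arguments differ by $X^1_t+X^2_t$. Since $S_t$ is an integer, $\bar Y_t\in\{\lfloor Y_t\rfloor,\lceil Y_t\rceil\}$, with mean $Y_t$. The function $g$ is affine between consecutive integers, so the expected inventory cost is unchanged.

**Completing the analysis.** In both cases the rounding is monotone and uses no future information, so the result is a window policy. Cumulative receipts change by at most one, which leaves the long-run purchase cost unchanged. The policy is $B$-bounded.

On periods $1,\dots,k_j-1$ of a $j$-window, $X^j$ is affine with slope in $[0,B]$. On a finite set of points, $\lceil y\rceil=\lfloor y+1-\eta\rfloor$ for all small $\eta>0$. The rounded receipts therefore satisfy (4), and we have a lattice policy.

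Apply Lemma 2 and let $C(\pi)$ approach $\mathrm{OPT}$. Since $q\ge14$,
$$WLP^*\le\Big(\frac{q+1}q\cdot\frac{q+7}{q-2}+\frac1q\Big)\mathrm{OPT}\le\Big(1+\frac{14}q\Big)\mathrm{OPT}\le(1+\varepsilon)\mathrm{OPT}.$$
This proves Proposition 1.

The algorithm solves $(WLP)$ and returns the policy of Lemma 2. The LP has size $(LGB)^{O(J^2q^2)}$ and coefficients of polynomial bit length. As $J\le L$, the running times in Theorem 1 follow. ∎

## 4. Approximation Scheme for Any Number of Suppliers

A simpler clock shows that suppliers with similar lead times can be merged.

**Lemma 6.** *Group the suppliers by the value of $\lfloor\log_{1+1/q}(L_j/L_J)\rfloor$, and keep only the slowest supplier in each group. The optimum of the resulting instance is at most $(1+1/q)^2\,\mathrm{OPT}$.*

*Proof.* Take a policy $\pi$ and the plan given by Lemma 3. Use the clock that skips one uniformly random residue class modulo $q+1$, so that $1/\beta=1+1/q$. Any $d+\lfloor d/q\rfloor$ consecutive periods contain at least $\lfloor d/q\rfloor$ skipped periods. Lemma 4 thus gives a bounded plan of cost at most $(1+1/q)^2C(\pi)$ in which $x^j$ has delay $L_j+\lfloor L_j/q\rfloor$.

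The slowest supplier in the group of $j$ has an integer lead time below $(1+1/q)L_j$. It can therefore deliver $x^j$, and its unit cost is no higher. Apply Lemma 1 to the redirected plan, and take the infimum over $\pi$. ∎

The reduced instance has $O(\varepsilon^{-1}\log(2L_1/L_J))$ suppliers. Applying Theorem 1 to it with accuracy $\varepsilon/3$ gives the ratio $(1+1/q)^2(1+\varepsilon/3)\le1+\varepsilon$. This proves Corollary 1.

## 5. Conclusion

With a fixed number of suppliers, a constant number of schedule revisions per lead time is enough for near-optimal cost. This replaces a state space that is exponential in the lead times by one of polynomial size. Three questions remain open.

**Many suppliers.** Corollary 1 is only quasi-polynomial. Our proof pays for a separate clock at each scale of lead times, and the LP stores a pipeline at each scale. A PTAS for unbounded $J$ seems to require an argument that avoids both costs.

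**Indivisible units.** For $J\ge3$, our policies may order fractional amounts, and the running time depends on $1/\sigma$. Both limitations arise in the final rounding, which is lossless for two suppliers.

**Faster schemes.** The exponent in Theorem 1 is too large for direct use. We do not know whether dual sourcing has a fully polynomial scheme, or a scheme that is polynomial in $\log L$ and $\log M$.

## Appendix A. Proof of Lemma 1

Simulate the $K$-bounded warm-start policy on the real demands. Let $P$ be its initial position, before any order is placed. The real policy copies the simulated orders, with one correction. If $P\ge0$, it orders $P$ extra units from supplier 1 at time $0$. If $P<0$, it omits the first $|P|$ units that the simulation orders.

The simulated position never falls below $-K$. So by time $t$, the simulation has ordered at least $S_t-K-P$ units. The correction is therefore complete by the first time $\tau$ with $S_\tau\ge K$. We have $\mathbb E\tau<\infty$, because $\mu>0$.

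After time $\tau+L$, the two systems have the same receipts and the same net inventory. Until then, their period costs differ by at most a constant. Their long-run average costs are therefore equal. If the simulation is integral, so is the correction. ∎

## Appendix B. Proof of Lemma 3

We may assume that $C(\pi)<\infty$. Let $A=7qLM$. We bound the inventory from below, then from above, and finally pass to a stationary limit.

### B.1 Bounding the Backlog

Let $Y_t$ be the net inventory of $\pi$, and let $P_t$ be its position after ordering at time $t$. Every policy satisfies
$$Y_t\le P_t,\qquad P_t\ge P_{t-1}-M,\qquad Y_{t+L}\ge P_t-LM. \tag{11}$$

A new policy $\pi'$ simulates $\pi$ and copies its orders, except during *episodes*. An episode starts at the first time $s$, after the previous episode, with $P_s<-2A$. It ends at the first time $e>s$ with $Y_e\ge-A$, if there is one. At times in $[s,e]$, the policy $\pi'$ uses only supplier 1. It orders up to position $-A$ at times in $[s,e)$, and up to $P_e$ at time $e$. These orders are nonnegative.

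Primes denote the quantities of $\pi'$. We have $P'_t=P_t$ outside the intervals $[s,e)$, and $P'_t\ge-2A$ at all times. By (11), $Y'_t\ge-3A$ at all times.

**Holding cost.** For $t\in(s,e]$, we have $Y'_t\le-A$. The orders placed by $\pi'$ before time $e$ total at most $S_e-A$. This is at most $S_e+Y_e$, the amount that $\pi$ has received by time $e$. Hence $Y'_t\le Y_t$ for $t\in(e,e+L)$.

From time $e+L$ to the start of the next episode, $Y'_t=Y_t$. Indeed, the orders placed by time $e$ have then arrived in both systems and have equal totals, while later orders are identical. So $\pi'$ never pays more holding cost than $\pi$. It also never buys more from a supplier $j\ge2$.

**Backlog cost.** The inventories differ only on the intervals $(s,e+L)$. For $t\in[s+L,e)$, we have $Y_t<-A$ and $Y'_t\ge-A-LM$. The extra backlog in such a period is at most $(LM/A)\,Y_t^-$. Each interval has at most $2L$ other periods, and these contribute at most $6AL$ in total.

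By (11), $Y_t\le P_t<-A$ in each of the $A/M$ periods of $(s-A/M,s]$. These periods come after time $0$ and after the end of the previous episode. They are therefore disjoint for distinct episodes, and they contribute at least $A^2/M$ to $\sum_tY_t^-$ per episode. On every sample path and for every $T$, it follows that
$$\sum_{t\le T}(Y'_t)^-\le\Big(1+\frac{7LM}A\Big)\sum_{t\le T}Y_t^-.$$
Thus $C(\pi')\le(1+1/q)\,C(\pi)$.

### B.2 Bounding Orders and Stock

We now build a policy $\pi''$ from $\pi'$. Call supplier $j$ *full* if the net inventory of $\pi''$, plus its outstanding orders from $j$, is at least $LM$. At each time, $\pi''$ does the following.

1. It copies each order of $\pi'$ from a supplier $j\ge2$, stopping as soon as $j$ is full.
2. It adds all other units ordered by $\pi'$ to a debt.
3. It orders from supplier 1 until the debt is cleared or supplier 1 is full.

No unit arrives earlier than under $\pi'$, so $Y''_t\le Y'_t$. We claim that equality holds whenever $Y''_t<0$.

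If $j$ is full after ordering at a time $s\in[t-L,t-L_j]$, then $Y''_t\ge LM-(t-s)M\ge0$. So when $Y''_t<0$, no supplier is full at such a time. In particular, the debt is zero at time $t-L$, and every unit ordered by $\pi'$ up to then reaches $\pi''$ by period $t$. Every later order of $\pi'$ that arrives by period $t$ is copied in full. This proves the claim.

It follows that $g(Y''_t)\le g(Y'_t)$ and $Y''_t\ge-3A$. Purchases from suppliers $j\ge2$ do not increase, so $C(\pi'')\le C(\pi')$.

Each order of $\pi''$ is at most $LM+3A\le4A$. A positive order is placed only when the net inventory is below $LM$. The position therefore never exceeds $LM+4JLA\le5JLA=B_0$, and $\pi''$ is $B_0$-bounded.

### B.3 Passing to a Stationary Plan

Under $\pi''$, let $Z_t=(D_t,Y_t,(x^j_{t+L_j})_j)$ for $t\ge1$, and set $Z_t=Z_1$ for $t\le0$. These vectors lie in a compact set. Let $\tau$ be independent and uniform on $\{1,\dots,T\}$. As $T\to\infty$, the laws of $(Z_{\tau+t})_{t\in\mathbb Z}$ have a weak limit point, and this limit is stationary.

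Equation (1) is a closed condition on finitely many coordinates, so it holds in the limit. The period cost is a continuous function of finitely many coordinates, so its limiting mean is at most $C(\pi'')$. For every continuous function $F$ of finitely many $Z_s$ with $s<t$, the identity
$$\mathbb E\big[\mathbf 1\{D_t=d\}\,F\big]=\Pr[D_1=d]\cdot\mathbb EF$$
also passes to the limit. Hence, in the limit, $(D_s)_{s>t}$ is i.i.d. with the correct law and is independent of $(Z_s)_{s\le t}$.

Finally, replace $Z_t$ by $\mathbb E[Z_t\mid D]$. By this independence and by stationarity, the result is a fixed function of $(D_t,D_{t-1},\dots)$. Since $x^j_t$ is a coordinate of $Z_{t-L_j}$, it becomes a signal of delay $L_j$. Conditional expectation preserves (1), nonnegativity and the bound $B_0$. By Jensen's inequality, it does not increase the cost. This is the required plan. ∎
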